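# Alperin's weight conjecture with automorphisms, and the Alperin–McKay conjecture for abelian defect groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $B$ be a $p$-block of a finite group. We prove that every automorphism stabilising $B$ fixes as many irreducible Brauer characters of $B$ as conjugacy classes of $B$-weights. The identity automorphism gives the blockwise Alperin weight conjecture. The proof counts branched covers of a $p$-adic elliptic curve and does not use the classification of finite simple groups. For blocks with abelian defect groups, and with the help of known theorems, we deduce the Alperin–McKay conjecture, its Isaacs–Navarro Galois refinement, and Brauer's $k(B)$-conjecture.

## 1. Introduction

Let $p$ be a prime and $B$ a $p$-block of a finite group $G$. Let $D$ be a defect group of $B$ and $b$ the Brauer correspondent of $B$ in $N_G(D)$. The *Alperin–McKay conjecture* [A76] says that $B$ and $b$ have equally many irreducible characters of height zero.

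A *weight* of $G$ is a pair $(Q,\theta)$, where $Q$ is a $p$-subgroup and $\theta\in\operatorname{Irr}(N_G(Q)/Q)$ has defect zero. It belongs to $B$ if the block of $N_G(Q)$ containing $\theta$ induces to $B$. Let $\operatorname{Alp}(B)$ be the set of $G$-classes of such weights. *Alperin's weight conjecture* [A87] says that $|\operatorname{IBr}(B)|=|\operatorname{Alp}(B)|$.

### Previous results

Cabanes and Späth [CS17] constructed automorphism-equivariant character correspondences in type $\mathsf A$, as a step towards the McKay conjecture and its block version. They have since proved the McKay conjecture [CS26], using the reduction of [IMN] and the classification. The best results on the block conjectures that I can cite are these.

* Ruhstorfer [Ru] proved the Alperin–McKay conjecture for $p=2$. For odd $p$ it has remained open, even for abelian defect groups.
* Knörr and Robinson [KR] reformulated the weight conjecture as the vanishing of an alternating sum. Navarro–Tiep [NT] and Späth [S] reduced it to inductive conditions on simple groups.
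* Those conditions are known for many families, including type $\mathsf A$ [FLZ] and, most recently, types $\mathsf B$ and $\mathsf C$ and the sporadic groups [Z]. They are not known for all simple groups.

### Results

A superscript on a set denotes its fixed points.

**Theorem A.** *Let $B$ be a $p$-block of a finite group $G$, and let $a$ be an automorphism of $G$ stabilising $B$. Then*
$$|\operatorname{IBr}(B)^a|=|\operatorname{Alp}(B)^a|.$$

So the blockwise weight conjecture holds for all finite groups and all primes. Moreover $\operatorname{IBr}(B)$ and $\operatorname{Alp}(B)$ afford the same permutation character of $\operatorname{Aut}(G)_B$. They are therefore equivariantly in bijection for every subgroup of $\operatorname{Aut}(G)_B$ with cyclic image in $\operatorname{Out}(G)$.

Let $\mathcal I$ be the group of automorphisms of $\mathbb Q^{\rm ab}$ fixing all roots of unity of order prime to $p$. It stabilises every $p$-block.

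**Theorem B.** *Suppose that $D$ is abelian. Let $a\in\operatorname{Aut}(G)$ stabilise $B$ and $D$, and let $\sigma\in\mathcal I$. Then*
$$|\operatorname{IBr}(B)^a|=|\operatorname{IBr}(b)^a|\qquad\text{and}\qquad|\operatorname{Irr}(B)^{a\sigma}|=|\operatorname{Irr}(b)^{a\sigma}|.$$

**Corollary C.** *Every block with abelian defect group $D$ satisfies the Alperin–McKay conjecture, its Galois refinement by Isaacs and Navarro [IN], and Brauer's inequality $|\operatorname{Irr}(B)|\le|D|$.*

Theorems A and B are independent of the classification. Corollary C uses it through [KM] and [GMRS].

I do not prove the Alperin–McKay conjecture for non-abelian defect groups. Nor do I treat Galois automorphisms that move $p'$-roots of unity, as in the conjecture discussed in [HY].

### Method and credit

The Knörr–Robinson sum is a $p$-adic limit of weighted counts of solutions of
$$[x,y]\,u_1\cdots u_n=1,$$
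where $n$ is a power of $p$ and all $u_j$ are $p$-singular. Solutions generating a group with a suitable normal $p$-subgroup have weight zero. We view the other solutions as branched covers of an elliptic curve and show that they lie in orbits of length divisible by a high power of $p$.

For a cover in a short orbit, differentiation with respect to a few branch points defines a nontrivial $p$-subgroup of the monodromy group. A rotational symmetry of the cover then forces this subgroup to be normal.

The chain method is due to Knörr and Robinson, the poset contraction to Quillen [Q], and the counting formula to Frobenius. Lemma 4.1 is due to Dwork and Robba [DR]; see also [L].

I also have an unconfirmed recollection, for which I can give no reference, of an announcement by OpenAI of a proof of the numerical weight conjecture using $p$-singular tuples, genus-one curves and inseparability. That recollection influenced the strategy used here. If it is accurate, priority for that strategy, and for the case $a=1$ of Theorem A with its known consequences, belongs there. No step below relies on it, and I know of no earlier proof of the statements with automorphisms.

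## 2. Covers of a Tate curve

Put $\mathbf C=\mathbb C_p$, with $|p|=1/p$. Logarithms are to base $p$. For a valued field $K$, let $K^\circ$ be its valuation ring and $\widetilde K$ its residue field. Every valued field below contains $\mathbf C$ and has value group $p^{\mathbb Q}$. This group is divisible, so **all inertia groups of these valuations are pro-$p$ groups**.

Fix a power $n$ of $p$ and a rational number $\varepsilon>0$. Choose $\varrho\in\mathbf C$ with $\log|\varrho|=-\varepsilon/n$. Let
$$E=\mathbb G_m/\varrho^{n\mathbb Z}$$
be the Tate elliptic curve over $\mathbf C$, with origin $O$.

Let $F$ be the completion of $\mathbf C(t_j:j\in\mathbb Z/n)$ for the Gauss norm. Let $\overline F$ be an algebraic closure of $F$, and $\Omega$ its completion. Let $P_j\in E(F)$ be the class of $\varrho^jt_j$. No $P_j$ is $\mathbf C$-rational.

Let $\Gamma$ be the group of isometric $\mathbf C$-automorphisms $\gamma$ of $\overline F$ that satisfy $\gamma(t_j)=t_{j+\iota(\gamma)}$ for all $j$, for some $\iota(\gamma)\in\mathbb Z/n$. The homomorphism $\iota$ is onto, with kernel $\operatorname{Gal}(\overline F/F)$. Let $\alpha_\gamma$ be $\gamma$ followed by translation by the class of $\varrho^{\iota(\gamma)}$. This defines a semilinear action of $\Gamma$ on $E_{\overline F}$, with
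$$\alpha_\gamma(P_j)=P_{j+\iota(\gamma)}.$$

Let $A$ be a finite group. An *$A$-cover* is a smooth projective curve $Z$, possibly disconnected and finite over $E_{\overline F}$, with an action of $A$ making it an $A$-torsor away from the $P_j$. By Riemann's existence theorem, isomorphism classes of $A$-covers correspond to $A$-conjugacy classes of tuples
$$(x,y,u_1,\dots,u_n)\in A^{n+2},\qquad x^{-1}y^{-1}xy\,u_1\cdots u_n=1.\tag{1}$$
The class of $u_j$ is the local monodromy at $P_j$. The *monodromy group* $H=\langle x,y,u_1,\dots,u_n\rangle$ is the stabiliser of a component of $Z$. Let $H_0$ be the normal closure of the $u_j$ in $H$.

The group $\Gamma$ acts on the finite set of isomorphism classes of $A$-covers. It preserves the conjugacy class of $H$. Since it fixes all roots of unity, it permutes the $n$ local monodromy classes cyclically.

**Theorem 2.1.** *Given $A$, $p$ and $s\ge1$, there is an $\varepsilon$ such that the following holds for all sufficiently large powers $n$ of $p$. Let $Z$ be an $A$-cover for which every $u_j$ has order divisible by $p$. If the length of its $\Gamma$-orbit is not divisible by $p^s$, then $O_p(H_0)\ne1$.*

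The proof occupies §§3–5.

## 3. Derivations

For a derivation $\partial$ write $\partial_r=\partial^r/r!$. The Taylor map $f\mapsto\sum_r(\partial_rf)h^r$ is a ring homomorphism.

Call a $\mathbf C$-linear derivation of a valued field $K$ *integral* if $|\partial_rf|\le|f|$ for all $f$ and $r$. Equivalently, the Taylor map sends $K^\circ$ into $K^\circ[[h]]$.

**Lemma 3.1.** *Let $\partial$ be an integral derivation of a complete field $K$.*

*(a) Setting $\partial X=0$, or $\partial X=1$, extends $\partial$ to an integral derivation of the Gauss completion of $K(X)$.*

*(b) The extension of $\partial$ to a finite unramified extension of $K$ is integral.*

*(c) If $K'/K$ is Galois of degree at most $N$, the Taylor series of every element of $K'$ converges for $|h|<p^{-2N}$.*

*Proof.* (a) The Taylor map sends a polynomial of Gauss norm $1$ to a unit of $K(X)^\circ[[h]]$. Pass to quotients of such polynomials and then to the completion.

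(b) The valuation ring of the extension is $K^\circ[\vartheta]$, where $\vartheta$ is a root of a monic polynomial whose derivative at $\vartheta$ is a unit. By Hensel's lemma for the $h$-adic topology, the Taylor series of $\vartheta$ has integral coefficients.

(c) The inertia group is a $p$-group. So $K'$ is obtained from an unramified extension by adjoining at most $N$ successive $p$-th roots.

Suppose all Taylor series from an intermediate field converge for $|h|<\rho$. The series of an element $g\ne0$ of that field is then invertible on this disc. Hence it equals $g(1+v(h))$ with $|v(h)|\le|h|/\rho$. The binomial series $(1+v)^{1/p}$ converges for $|v|<p^{-2}$. So after adjoining $g^{1/p}$, all Taylor series converge for $|h|<p^{-2}\rho$. Start with $\rho=1$, using (b). ∎

**Lemma 3.2.** *Let $L/F$ be finite. Suppose the inseparable degree of $\widetilde L/\widetilde F$ is at most $p^d$, where $d<n$. Then $L$ has an integral derivation $\partial$ such that $\partial t_i=1$ for some $i$, and $\partial t_j=0$ for all but at most $d+1$ indices $j$.*

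*Proof.* The space of differentials of $\widetilde L$ over $\overline{\mathbb F}_p$ has dimension $n$. The differentials of the residues of the $t_j$ span a subspace of codimension at most $d$. So we can choose $w_j\in L^\circ$, for $j\in\mathbb Z/n$, whose residues form a separating transcendence basis of $\widetilde L$, with $w_j=t_j$ for at least $n-d$ indices. Let $i$ be one of these indices.

The closure $F'$ of $\mathbf C(w_j:j\in\mathbb Z/n)$ in $L$ is a Gauss completion. By Hensel's lemma, $L$ contains a finite unramified extension $L'$ of $F'$ with residue field $\widetilde L$. We claim that $L'=L$.

By the Grauert–Remmert stability theorem [BGR, §§3.6.2, 5.3.2], finite extensions of $F$ have no defect. Thus $[L:F]=[\widetilde L:\widetilde F]$, and $L^\circ$ is a finite free $F^\circ$-module. Since $L'$ and $L$ have the same residue field, there is $c\in\mathbf C$ with $0<|c|<1$ such that the ring $L'^\circ+cL^\circ$ contains a basis of this module and all the $t_j$.

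This ring is open, and it contains the inverse of each of its elements of absolute value $1$. So it contains $F^\circ$, and therefore equals $L^\circ$. Iterating shows that the complete field $L'$ is dense in $L$, which proves the claim.

Now take $\partial=\partial/\partial w_i$. It is integral by Lemma 3.1(a) and (b). ∎

## 4. Rational functions on a symmetric cover

In this section analytic spaces are Berkovich spaces over $\Omega$.

**Lemma 4.1.** *An étale torsor over the open unit disc, under a group of order at most $N$, splits over every open subdisc of radius $\beta=p^{-3N}$.*

*Proof.* The subdisc lies in a closed disc of radius $p^{-N}$. Rescale this to $|X|\le1$, with the subdisc centred at $0$, and let $U$ be the affinoid above it. The derivation $\partial=d/dX$ extends to $\mathcal O(U)$.

Let $v\in U$ lie above $0$ and let $f\in\mathcal O(U)$. By the maximum principle, $|\partial_rf(v)|$ is at most the maximum of $|\partial_rf|$ at the points above the Gauss point. By Lemma 3.1(a) and (c), $\sum_r\partial_rf(v)X^r$ converges for $|X|<p^{-2N}$. These Taylor series define a section through $v$ over the subdisc. ∎

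We use the following standard facts about the analytification of a smooth connected projective curve $Y$; see [BPR] and [ABBR].

* $Y^{\rm an}$ is arcwise connected. Its non-classical points carry a canonical path metric, which is preserved by automorphisms of $Y$ that are semilinear over isometries of $\Omega$. An open disc in $Y^{\rm an}$ has exactly one boundary point.
* Under a finite morphism of curves, finite subgraphs pull back to finite subgraphs, paths lift from any starting point, and a lift is no longer than the original path.
* *Slope formula.* For a nonzero rational function $f$, the function $\log|f|$ is piecewise affine. Its outgoing slopes at a type 2 point sum to zero. Its eventual slope towards a classical point $v$ is $-\operatorname{ord}_vf$.

Let $\deg f$ be the number of poles of $f$, counted with multiplicity. For a finite subgraph $\Sigma$ with type 2 vertices, and all but finitely many real $\lambda$,
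$$\sum_{\xi\in\Sigma,\ \log|f|_\xi=\lambda}\bigl|\text{slope of }\log|f|\text{ at }\xi\bigr|\ \le\ \deg f.\tag{2}$$
To see this, enlarge $\Sigma$ to a skeleton reaching far enough towards all zeros and poles, and sum the slope formula over the vertices where $\log|f|>\lambda$. In particular, every slope has absolute value at most $\deg f$.

The skeleton $S$ of $E^{\rm an}$ is a circle of length $\varepsilon$. Each component of $E^{\rm an}\setminus S$ is an open unit disc containing at most one $P_j$. The map $\alpha_\gamma$ rotates $S$ by the fraction $\iota(\gamma)/n$ of a full turn.

**Proposition 4.2.** *Let $\pi:Y\to E_\Omega$ be a connected Galois cover of degree dividing $N$, unramified outside the $P_j$. Suppose that $\alpha_\gamma$ lifts to $Y$, where $\iota(\gamma)$ has order $m_0$. Put*
$$\ell=3N(N+1),\qquad \Theta=N\varepsilon+\frac{2\ell N\cdot N!}{m_0}.$$
*Then for every nonzero rational function $f$ on $Y$ and all $\xi,\xi'\in\pi^{-1}(S)$,*
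$$\bigl|\log|f|_\xi-\log|f|_{\xi'}\bigr|\le\Theta\deg f.$$

*Proof.* The graph $S'=\pi^{-1}(S)$ has at most $N$ components and total length at most $N\varepsilon$.

*Points far from $S$.* We claim that a point of $Y^{\rm an}$ whose image is at distance more than $\ell$ from $S$ lies in an open disc disjoint from $S'$. Its image lies in an open subdisc of radius $p^{-\ell}=\beta^{N+1}$ of a component $\{|z|<1\}$ of $E^{\rm an}\setminus S$. If this component contains no branch point, Lemma 4.1 gives the claim.

Otherwise put the branch point at $z=0$. By Abhyankar's lemma, the normalised pullback of the cover along $z=w^N$ is étale, so it splits over $|w|<\beta$. Each component above $|z|<\beta^N$ is therefore a quotient of the disc $|w|<\beta$ by a group of roots of unity, and is itself an open disc. A subdisc of radius $\beta^{N+1}$ outside $|z|<\beta^N$ lies in an open disc of radius $\beta^N$ without branch points, and Lemma 4.1 applies again. This proves the claim.

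*Short bridges.* An arc with endpoints in $S'$ cannot enter an open disc disjoint from $S'$, because it would pass twice through the boundary point. By the claim and path lifting, every point of such an arc is within distance $\ell$ of $S'$.

Call an arc a *bridge* if it has length at most $2\ell$ and meets $S'$ exactly in its endpoints. Since $Y^{\rm an}$ is arcwise connected, any two components of $S'$ are linked by a chain of components with consecutive distances at most $2\ell$. Cutting shortest paths where they meet $S'$, we see that the components of $S'$ form a connected graph with bridges as edges.

*Many parallel bridges.* Let $\alpha$ be the $N!$-th power of the given lift. It stabilises each component of $S'$, and it induces a rotation of $S$ of order $m\ge m_0/N!$.

The interior of a bridge lies above a single component of $E^{\rm an}\setminus S$. Its images under $1,\alpha,\dots,\alpha^{m-1}$ therefore have disjoint interiors, and they all join the same two components $S'_1,S'_2$.

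Suppose the ranges of $\log|f|$ on $S'_1$ and $S'_2$ are separated by an interval $J$ of length $g>0$. For almost all $\lambda\in J$, the $j$-th of these bridges first crosses the level $\lambda$ with some absolute slope $s_j(\lambda)>0$. By (2), $\sum_js_j(\lambda)\le\deg f$. Adding the lengths of the bridges and using Cauchy–Schwarz gives
$$2\ell m\ \ge\ \int_J\sum_{j=1}^m\frac{d\lambda}{s_j(\lambda)}\ \ge\ \frac{g\,m^2}{\deg f}.$$
So $g\le(2\ell/m)\deg f$.

The ranges of $\log|f|$ on the components of $S'$ have total length at most $N\varepsilon\deg f$. Any two components are linked by fewer than $N$ bridges. The stated bound follows. ∎

## 5. Proof of Theorem 2.1

Put $N=|A|$ and $d=s+N$. We may assume that $p$ divides $N$. Choose $\varepsilon$ so small, and then $n>d$ so large, that
$$(d+1)N\Bigl(N\varepsilon+\frac{2\ell N\cdot N!\,p^s}{n}\Bigr)\le\frac1N.\tag{3}$$
Let $Z$ be as in the theorem. Choose a point of $Z$ above $O$. Let $\pi:Y\to E_{\overline F}$ be the component containing it, with Galois group $H$.

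**Step 1: consequences of a short orbit.** The image under $\iota$ of the stabiliser of $Z$ has $p$-power index in $\mathbb Z/n$, and this index divides the orbit length. So some $\alpha_\gamma$, with $\iota(\gamma)$ of order at least $n/p^s$, lifts to $Z$. After composition with an element of $A$, the lift preserves $Y$. By (3), Proposition 4.2 applies to $Y$ with
$$(d+1)N\,\Theta\le1/N.\tag{4}$$

The inertia subgroup $W$ of $\operatorname{Gal}(\overline F/F)$ is a normal pro-$p$ subgroup of $\Gamma$. The length of the $W$-orbit of $Z$ is thus a power of $p$ dividing the length of the $\Gamma$-orbit, so it is less than $p^s$. The $W$-orbit of the *pointed* cover has length at most $Np^s\le p^d$.

A pointed $A$-cover has no nontrivial automorphism. Hence it descends uniquely to its field of moduli $L$, a finite extension of $F$. The inseparable degree of $\widetilde L/\widetilde F$ is at most $[LF^{\rm ur}:F^{\rm ur}]$, which is the length of that $W$-orbit. So Lemma 3.2 supplies a derivation $\partial$ of $L$ and an index $i$.

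The component $Y$ also descends to $L$, and $M=L(Y)$ is Galois over $L(E)$ with group $H$. Extend $\partial$ to $L(E)$ by making it zero on $\mathbf C(E)$. Then extend it uniquely to $M$ and to $\overline F(Y)$. By uniqueness, $\partial$ commutes with $H$.

Scale the coordinate $X$ of $\mathbb G_m$ so that $P_j$ is given by $X=\varrho^{j-i}t_j$. Let $\eta\in S$ be the Gauss point $|X|=1$.

**Step 2: poles of derivatives.** Let $R\subset M$ be the ring of functions regular outside $\pi^{-1}(O)$.

At a point not above any $P_j$, the map $\pi$ is étale, so $\partial$ preserves the local ring. Above $O$ it does not increase pole orders, because there is a local parameter in $\mathbf C(E)$.

Consider a point above $P_j$ with ramification index $e$. The completed function field is $\overline F((\varpi))$, where $\varpi^e=X-\varrho^{j-i}t_j$. Here $\partial$ acts on the coefficients and by
$$\partial\varpi=-\frac{\varrho^{j-i}\,\partial t_j}{e}\,\varpi^{1-e}.\tag{5}$$
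Indeed, by continuity of $\partial$ on $F$, the derivation so defined kills the Taylor expansion of every element of $\mathbf C(E)$. So it agrees with $\partial$ on $\overline F(Y)$.

Thus $\partial$ lowers the order of vanishing at this point by at most $e$, and not at all if $\partial t_j=0$. The ramification indices above $P_j$ sum to $|H|\le N$. Hence, whenever $f\in R$ and $\partial_rf\ne0$,
$$\deg(\partial_rf)\le\deg f+r(d+1)N.\tag{6}$$

For $\xi\in\pi^{-1}(\eta)$ and $f\in M$ define
$$\operatorname{gr}_\xi(f)=\max\Bigl(0,\ \limsup_{r\to\infty}\frac1r\log|\partial_rf|_\xi\Bigr).$$
Apply Proposition 4.2 to $\partial_rf$ and use (4) and (6). This gives
$$\operatorname{gr}_{\xi'}(f)\le\operatorname{gr}_\xi(f)+1/N\qquad(f\in R,\ \ \xi,\xi'\in\pi^{-1}(\eta)).\tag{7}$$

**Step 3: a filtration by $p$-subgroups.** Fix $\xi$ above $\eta$. For $c\ge0$ put
$$M_c=\{f\in M:\operatorname{gr}_\xi(f)\le c\}.$$
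By the Leibniz rule, $M_c$ is a ring.

The completion of $L(E)$ at $\eta$ is the Gauss completion of $L(X)$. On it, $\partial$ is the extension with $\partial X=0$. Let $I\le H$ be the inertia group of the valuation $\xi$ in $M/L(E)$. By Lemma 3.1(a) and (b), $M_0$ contains the inertia field $M^I$.

So each $M_c$ is a field between $M^I$ and $M$. The groups
$$Q_c=\operatorname{Gal}(M/M_c)\le I$$
are $p$-groups, and they decrease as $c$ grows.

We also have $Q_c\le H_0$. The pointed cover $Y/H_0\to E$ is unramified, so it comes from a pointed cover $E'\to E$ over $\mathbf C$. By uniqueness of descent, $M^{H_0}=L\cdot\mathbf C(E')$. The derivation $\partial$ kills $\mathbf C(E')$, because this field is algebraic over $\mathbf C(E)$. Thus $M^{H_0}\subseteq M_0$.

**Step 4: $Q_c\ne1$ for $c<1$.** The disc $|X-t_i|<1$ has boundary point $\eta$. It contains $P_i$, but neither $O$ nor any other $P_j$. Let $U$ be its preimage in $Y^{\rm an}$, and let $v\in U$ lie above $P_i$. By hypothesis, $p$ divides the ramification index $e$ at $v$.

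Choose $f\in R$ with a simple zero at $v$, say $f=c_1\varpi+O(\varpi^2)$ with $c_1\ne0$. By Step 2, the function $f_r=(X-t_i)^r\partial_rf$ is analytic on $U$. By (5), its expansion at $v$ is
$$f_r=(-1)^r\binom{1/e}{r}c_1\varpi+O(\varpi^2).$$
Since $p\mid e$, we have $\bigl|\binom{1/e}{r}\bigr|=|e|^{-r}|r!|^{-1}\ge p^r$. Cauchy's inequality on a fixed small disc around $v$ gives $\sup_U|f_r|\ge c_2p^r$, with $c_2>0$ independent of $r$.

Apply the maximum principle to the coefficients of $\prod_{g\in H}(T-gf_r)$. Since $|X-t_i|_\eta=1$, it gives
$$\sup_U|f_r|\le\max_{\xi'\in\pi^{-1}(\eta)}|\partial_rf|_{\xi'}.$$
Thus $\operatorname{gr}_{\xi'}(f)\ge1$ for some $\xi'$ above $\eta$. The group $H$ is transitive on this fibre and commutes with $\partial$. So $\operatorname{gr}_\xi(gf)\ge1$ for some $g\in H$. Hence $M_c\ne M$ for $c<1$.

**Step 5: one of these subgroups is normal.** The chain
$$Q_0\ge Q_{1/N}\ge\dots\ge Q_{(N-1)/N}$$
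consists of $N$ nontrivial groups of order at most $N$. So two consecutive terms agree, say $Q_c=Q_{c+1/N}$.

Let $f\in R\cap M_c$ and $g\in H$. By (7),
$$\operatorname{gr}_\xi(gf)=\operatorname{gr}_{g^{-1}\xi}(f)\le c+1/N.$$
So $gf\in M_{c+1/N}=M_c$. The field $M_c=M^{Q_c}$ is the fraction field of $R^{Q_c}=R\cap M_c$, and it is therefore $H$-stable. Hence $Q_c$ is a nontrivial normal $p$-subgroup of $H$ contained in $H_0$. ∎

## 6. Alternating sums

We now return to blocks. Let $G\trianglelefteq A=G\langle a\rangle$ be finite groups and let $B$ be an $A$-stable block of $G$. For an automorphism $a$ one takes $A=G\rtimes\langle a\rangle$. Characters take values in $\mathbf C$. Put $\mathcal O=\mathbf C^\circ$, and let $\lambda_B$ be the central character of $B$ with values in $\overline{\mathbb F}_p$. Our reference for block theory is [N].

For $K\le G$, let $\operatorname{Irr}(K|B)$ and $\operatorname{IBr}(K|B)$ consist of the characters in those blocks of $K$ whose induction to $G$ is defined and equal to $B$. Block induction is transitive. It is always defined if $PC_G(P)\le K\le N_G(P)$ for some $p$-subgroup $P$ [N, 4.14].

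A *chain* is a sequence $C=(V_1<\dots<V_r)$ of nontrivial elementary abelian $p$-subgroups of $G$. Its length is $|C|=r\ge0$, and its stabilisers are $A_C$ and $G_C$. Every block of $G_C$ induces to $G$. For $H\le A$ put
$$\mu(H)=\sum_{C:\ H\le A_C}(-1)^{|C|}.$$

**Lemma 6.1.** *Let $Q\ne1$ be a $p$-subgroup of $G$.*

*(a) If $Q\le H\le N_A(Q)$, then $\mu(H)=0$.*

*(b) For every function $f$ on the subgroups of $N_A(Q)$ containing $Q$,*
$$\sum_{C:\ Q\le A_C}(-1)^{|C|}f\bigl(N_A(Q)\cap A_C\bigr)=0.$$

*Proof.* Put $V_0=\Omega_1(Z(Q))$. The poset of nontrivial $H$-stable elementary abelian $p$-subgroups $V$ of $G$ is contractible, through
$$V\ge C_V(Q)\le C_V(Q)V_0\ge V_0.$$
This gives (a). For (b), use Möbius inversion to write $f(K)=\sum_{Q\le H\le K}g(H)$, and apply (a). ∎

For $K\le G$, $y\in N_A(K)$ and $\sigma\in\mathcal I$, put
$$k_\sigma(K,y)=|\operatorname{Irr}(K|B)^{y\sigma}|,\qquad l(K,y)=|\operatorname{IBr}(K|B)^y|.$$
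Let $w(K,y)$ be the number of $y$-fixed $K$-classes of weights of $K$ that belong to blocks inducing to $B$. For any of these functions $\Phi$, put
$$\langle\Phi\rangle=\sum_C(-1)^{|C|}\sum_{y\in Ga\cap A_C}\Phi(G_C,y).$$

**Lemma 6.2.** *We have $\langle k_\sigma\rangle=\langle l\rangle$ for all $\sigma\in\mathcal I$. If $B$ has positive defect, then $\langle w\rangle=0$.*

*Proof.* Let $\sigma$ act on the $|G|_p$-th roots of unity as the $\kappa$-th power, with $p\nmid\kappa$. Let $K\le G$ be a subgroup all of whose blocks induce to $G$, and let $K_p$ be its set of $p$-elements.

For a class function $f$ on $K$, put $f_u(g)=f(ug)$ for $u\in K_p$ and $p$-regular $g\in C_K(u)$. By Brauer's second main theorem, $f\mapsto(f_u)_u$ identifies the span of $\operatorname{Irr}(K|B)$ with the $K$-fixed part of
$$\bigoplus_{u\in K_p}\operatorname{span}\operatorname{IBr}(C_K(u)|B).$$
The permutation $\chi\mapsto\chi^{y\sigma}$ is induced by the linear operator
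$$(T_yf)_u(g)=f_{yu^\kappa y^{-1}}(ygy^{-1})$$
on this direct sum. The trace of $T_y$ on the $K$-fixed part is the average, over the coset $Ky$, of the traces on the whole sum. Hence, for $y_0\in N_A(K)$,
$$\sum_{y\in Ky_0}k_\sigma(K,y)=\sum_{u\in K_p}\ \sum_{\substack{y\in Ky_0\\ yu^\kappa y^{-1}=u}}l(C_K(u),y).\tag{8}$$

Substitute (8) into $\langle k_\sigma\rangle$. The terms with $u=1$ give $\langle l\rangle$. For fixed $u\ne1$, the contribution of a chain $C$ depends, apart from its sign, only on $N_A(\langle u\rangle)\cap A_C$. These terms cancel by Lemma 6.1(b).

By orbit counting, $\sum_{y\in Ky_0}w(K,y)$ is the number of pairs consisting of an element $y\in Ky_0$ and a $y$-fixed weight $(Q,\theta)$ of $K$ with $\theta\in\operatorname{Irr}(N_K(Q)|B)$. Substitute this into $\langle w\rangle$. For fixed $Q\ne1$, the contribution of $C$ depends, apart from its sign, only on $N_A(Q)\cap A_C$. So these terms cancel too.

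There are no terms with $Q=1$. Indeed, $B$ has positive defect, and $O_p(G_C)\ne1$ for every nonempty chain $C$. ∎

**Lemma 6.3.** *Suppose $B$ has positive defect. There is an $A$-invariant element $z=\sum_gz(g)g\in\mathcal OG$, supported on $p$-singular elements, with $\lambda_B(z)=1$ and $\lambda_{B'}(z)=0$ for all blocks $B'\ne B$.*

*Proof.* Write $\widehat{\mathcal K}$ for the sum of an $A$-class $\mathcal K\subseteq G$. We first find a $p$-singular class with $\lambda_B(\widehat{\mathcal K})\ne0$.

Among the classes $\mathcal K=g^A\subseteq G$ with $\lambda_B(\widehat{\mathcal K})\ne0$, choose one whose defect group $P\in\operatorname{Syl}_p(C_A(g))$ has least order. Since $B$ has positive defect, $P\cap G\ne1$ by [N, 4.4]. If $g$ is $p$-singular we have the class we want. Otherwise choose $1\ne u\in Z(P)\cap G$. The class $\mathcal K'=(ug)^A$ is $p$-singular and also has defect group $P$.

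We claim that on $(\overline{\mathbb F}_pG)^A$, the character $\lambda_B$ factors through the Brauer homomorphism $\operatorname{Br}_P$. Let $v$ be in the kernel. Then $v\widehat{\mathcal K}$ is a combination of class sums whose defect groups are conjugate into $P$. It is also killed by $\operatorname{Br}_P$, so those defect groups are smaller than $P$. By minimality $\lambda_B(v\widehat{\mathcal K})=0$, and so $\lambda_B(v)=0$.

Put $T=N_A(P)$. By Sylow's theorem, $\mathcal K\cap C_G(P)=g^T$ and $\mathcal K'\cap C_G(P)=(ug)^T$. Taking $p'$-parts maps the second set onto the first. The fibres have size $m=|C_T(g):C_T(ug)|$, which is prime to $p$.

The $p$-parts of the elements of $(ug)^T$ lie in $Z(P)\cap G$, a central $p$-subgroup of $C_G(P)$. So $\operatorname{Br}_P(\widehat{\mathcal K'}-m\widehat{\mathcal K})$ is nilpotent. Hence $\lambda_B(\widehat{\mathcal K'})=m\lambda_B(\widehat{\mathcal K})\ne0$.

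Multiply the resulting $p$-singular class sum by the block idempotent of $B$ and by a suitable unit of $\mathcal O$. The product is still supported on $p$-singular elements, by weak block orthogonality [N, 3.7]. ∎

**Theorem 6.4.** *If $B$ has positive defect, then $\langle k_\sigma\rangle=\langle l\rangle=0$ for all $\sigma\in\mathcal I$.*

*Proof.* By Lemma 6.2 it suffices to prove $\langle k_1\rangle=0$. Take $z$ from Lemma 6.3. For $n$ a power of $p$, put
$$\Sigma_n=\sum\mu\bigl(\langle x,y,u_1,\dots,u_n\rangle\bigr)\,z(u_1)\cdots z(u_n),$$
where the sum is over the tuples (1) with $x,u_1,\dots,u_n\in G$ and $y\in Ga$. We compute the $p$-adic limit of $\Sigma_n$ in two ways.

*First, $\Sigma_n\to\langle k_1\rangle$.* Expand $\mu$ as a sum over chains. Let $z_C$ be the truncation of $z$ to $G_C$. For fixed $C$ and $y\in Ga\cap A_C$, the sum over $x,u_1,\dots,u_n\in G_C$ is the trace of the map
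$$v\longmapsto y^{-1}vy\,z_C^n$$
on the group algebra $\mathbf CG_C$.

The set $Ga\cap A_C$ is empty or a coset of $G_C$. Averaging conjugation over $G_C$ projects onto the centre, where $y$ permutes the primitive idempotents. Therefore, with $\omega_\chi$ the central character of $\chi$,
$$\Sigma_n=\sum_C(-1)^{|C|}\sum_{y\in Ga\cap A_C}\ \sum_{\chi\in\operatorname{Irr}(G_C)^y}\omega_\chi(z_C)^n.$$
By the definition of block induction, the residue of $\omega_\chi(z_C)$ is $1$ if $\chi\in\operatorname{Irr}(G_C|B)$, and $0$ otherwise. As $n$ runs through the powers of $p$, $\omega_\chi(z_C)^n$ tends to $1$ or $0$ accordingly.

*Second, $\Sigma_n\to0$.* Fix $s$, and take $\varepsilon$ and $n$ as in Theorem 2.1. The conditions $x,u_j\in G$ and $y\in Ga$ say that the induced $A/G$-cover is one specified unramified cover. The group $\Gamma$ fixes its class, because
$$H^1_{\text{ét}}(E_{\overline F},A/G)=H^1_{\text{ét}}(E,A/G)$$
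and translations act trivially on this group. So the covers that occur in $\Sigma_n$ form a union of $\Gamma$-orbits.

A cover with monodromy group $H$ contributes
$$|A:C_A(H)|\ \mu(H)\ z(u_1)\cdots z(u_n)\in\mathcal O.$$
This quantity is constant on $\Gamma$-orbits, since $z$ is $A$-invariant.

Suppose the contribution is nonzero. Then all $u_j$ are $p$-singular. Also $H_0\le G$ and $\mu(H)\ne0$, so $O_p(H_0)=1$ by Lemma 6.1(a). By Theorem 2.1 the orbit length is divisible by $p^s$.

Hence $\Sigma_n\in p^s\mathcal O$ for all large $n$. The sum $\Sigma_n$ does not depend on $\varepsilon$, and $s$ was arbitrary. So $\Sigma_n\to0$. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** We use induction on $|G|$. If $B$ has defect zero, both sets have one element. So assume $B$ has positive defect.

Suppose $P=O_p(G)\ne1$. Then $P$ acts trivially on every simple module and lies in every weight subgroup. So the irreducible Brauer characters and the weights of $G$ are identified with those of $G/P$.

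The block of a weight $(Q,\theta)$ is found by truncating central elements to $N_G(Q)$, mapping to $N_G(Q)/Q$, and applying $\omega_\theta$. This operation factors through the group algebra of $G/P$. Hence
$$\operatorname{IBr}(B)=\bigsqcup_{\overline B}\operatorname{IBr}(\overline B),\qquad \operatorname{Alp}(B)=\bigsqcup_{\overline B}\operatorname{Alp}(\overline B),$$
where $\overline B$ runs over the blocks of $G/P$ dominated by $B$. Both identifications commute with $a$. Apply induction to the $a$-stable blocks $\overline B$.

Now suppose $O_p(G)=1$. Then $G_C<G$ for every nonempty chain $C$. Induction, applied to the $y$-stable blocks of $G_C$ inducing to $B$, gives $l(G_C,y)=w(G_C,y)$. By Theorem 6.4 and Lemma 6.2,
$$0=\langle l\rangle-\langle w\rangle=|G|\bigl(l(G,a)-w(G,a)\bigr).\qquad∎$$

**Proof of Theorem B.** We use two standard facts about a block $B$ with abelian defect group $D$; see [A87] and [N].

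* The weight subgroups of $B$ are its defect groups, and reduction modulo $p$ identifies $\operatorname{Alp}(B)$ with $\operatorname{IBr}(b)$.
* If $u$ is a $p$-element and a block of $C_G(u)$ induces to $B$, then its defect groups are defect groups of $B$ containing $u$.

The first fact and Theorem A give the statement about Brauer characters.

By both facts and Brauer's first main theorem, the weights of $C_G(u)$ in blocks inducing to $B$ correspond to pairs $(D',\varphi)$. Here $D'$ is a $G$-conjugate of $D$ containing $u$, and $\varphi\in\operatorname{IBr}(C_G(u)\cap N_G(D')|B)$.

Apply (8) with $K=G$ and $y_0=a$. By Theorem A we may replace $l(C_G(u),y)$ by $w(C_G(u),y)$. For fixed $u$, the elements $y$ in (8) form a coset of $C_G(u)$, if there are any. Orbit counting therefore gives
$$|G|\,k_\sigma(G,a)=\sum_{D'}\ \sum_{u\in D'}\ \sum_{\substack{y\in Ga\cap N_A(D')\\ yu^\kappa y^{-1}=u}}l\bigl(C_G(u)\cap N_G(D'),y\bigr).$$
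Put $K=N_G(D)$. All conjugates $D'$ contribute equally, so the right side is
$$|G:K|\sum_{u\in D}\ \sum_{\substack{y\in Ka\\ yu^\kappa y^{-1}=u}}l(C_K(u),y).$$

The only block of $K$ inducing to $B$ is $b$, and $\operatorname{IBr}(C_K(u)|B)$ is empty for $p$-elements $u\notin D$. So by (8) for $K$, the last expression equals $|G|\,|\operatorname{Irr}(b)^{a\sigma}|$. ∎

**Proof of Corollary C.** By Kessar and Malle [KM], all irreducible characters in a block with abelian defect groups have height zero. Theorem B with $a=1$ then says that each $\sigma\in\mathcal I$ fixes equally many height-zero characters in $B$ and in $b$. For $\sigma=1$ this is the Alperin–McKay conjecture. For $\sigma$ acting with $p$-power order on the $|G|$-th roots of unity, it is the blockwise Galois refinement of [IN].

Brauer's inequality holds for blocks with normal defect groups, by Reynolds' reduction [Re] and the solution of the $k(GV)$-problem [GMRS]. So $|\operatorname{Irr}(B)|=|\operatorname{Irr}(b)|\le|D|$. ∎
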